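\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]

\def\RR{\mathbb R}
\def\cX{\mathcal X}
\def\cN{\mathcal N}
\def\cG{\mathcal G}
\def\cT{\mathcal T}
\def\cS{\mathcal S}
\def\cL{\mathcal L}
\def\sJ{{\sf J}}
\def\sU{{\sf U}}
\def\sK{{\sf K}}
\def\sM{{\sf M}}
\def\sB{{\sf B}}
\def\sC{{\sf C}}
\def\sE{{\sf E}}
\def\ve{\varepsilon}
\def\vr{\varrho}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title[Nonradial Stability of Relativistic Stars]
{The Schwarzschild Criterion and the Nonradial Stability of Relativistic Stars}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Static, spherically symmetric perfect fluid stars in general relativity are considered, with arbitrary stratification and with or without density jumps. It is shown that the energy of the linearized Einstein-Euler system is nonnegative on nonradial perturbations if and only if the Schwarzschild criterion holds. The compactness of the star is not restricted. The main result states that growing nonradial modes exist precisely when the criterion fails. In particular, a star which is stable against radial perturbations and against convection is linearly stable. This extends the Antonov-Lebovitz theorem to general relativity and solves a problem posed by Friedman and Stergioulas.
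\end{abstract}

\maketitle

\section{Introduction}

A nonrotating star is known to lose stability in two ways. It may collapse or expand radially, or its layers may overturn, which is the convective or Rayleigh-Taylor instability. In Newtonian gravity there is no third way. By the theorem of Antonov and Lebovitz \cite{An62,Le65}, a star which satisfies the Schwarzschild criterion is stable against all nonradial perturbations; see Lin, Wang and Zhu \cite{LWZ26} for a recent mathematical treatment.

In general relativity the radial problem is well understood, from the variational principle of Chandrasekhar \cite{Ch64} to the instability theorem and the turning point principle in \cite{HaLi21,HLR21}. Nonradial perturbations couple to gravitational waves \cite{ThCa67}, and much less is known about them. Thorne \cite{Th66} and Schutz \cite{Sch70} derived the relativistic Schwarzschild criterion as a local necessary condition. Moncrief \cite{Mo74} obtained a sufficient condition for nonradial stability and applied it to special models. The theory of canonical energy \cite{Fr78,GSW14,PSW16} reduces stability to the sign of a quadratic form, but it does not determine this sign.

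Detweiler and Ipser \cite{DeIp73} argued in 1973 that the Antonov-Lebovitz theorem remains true in general relativity. As Friedman and Stergioulas \cite{FrSt11,FrSt13} point out, that argument assumes that the normal modes are complete and that each of them can be continued to a Newtonian mode, whereas the gravitational wave modes have no Newtonian counterpart. They pose the problem of proving that a spherical star is stable whenever it is stable against convection and against radial perturbations. To our knowledge this has remained open. We prove it here, together with its converse.

We use units in which the speed of light and the gravitational constant are one. An {\em equilibrium} is a spacetime $\RR\times\RR^3$ with metric $-N^2dt^2+g$, containing a fluid at rest in a ball $B$. Let $\ve$ be the energy density, $p$ the pressure, and $b=\Gamma p$ the adiabatic bulk modulus, all extended by zero outside $B$. With
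$$N=e^u,\qquad q=\ve+p,$$
the Einstein-Euler equations become
\begin{equation}\label{static}
\begin{aligned}
&R_g=16\pi\ve,\qquad \nabla p+q\nabla u=0,\\
&\cS:=N(\Ric_g-\tfrac12R_g\,g)-\nabla^2N+g\,\Delta N-8\pi Np\,g=0.
\end{aligned}
\end{equation}
We work in isotropic coordinates, $g=\Omega^2g_0$ with $g_0$ Euclidean. All functions are radial, and we assume the following throughout.

\medskip\noindent
{\bf (A1)} $\Omega,N\in C^{1,1}(\RR^3)$ are positive, smooth near the origin, and tend to $1$ at infinity. Thus the exterior is a Schwarzschild spacetime.

\smallskip\noindent
{\bf (A2)} Finitely many spheres (possibly none), the {\em interfaces}, divide $B$ into layers. In each layer $\ve$ and $b$ are smooth and positive up to the interfaces. The pressure is continuous on $\RR^3$ and positive in $B$.

\smallskip\noindent
{\bf (A3)} The surface is {\em liquid} or {\em gaseous}. In the first case $\ve$ and $b$ are smooth and positive up to $\partial B$. In the second case $\ve\asymp d^n$, $|\nabla\ve|\le Cd^{n-1}$ and $b\asymp d^{n+1}$ near $\partial B$, where $d$ is the distance to $\partial B$ and $n>0$.

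\medskip

No relation between $b$ and the equilibrium profiles is imposed, so entropy and composition may vary with the radius. Let $\nu$ be the outer unit normal of the spheres $|x|={\rm const}$, and let $[\![\cdot]\!]$ denote the outer minus the inner trace. The {\em Schwarzschild criterion} is the condition
\begin{equation}\label{SC}
\partial_\nu\ve\le\frac{\ve+p}{b}\,\partial_\nu p\quad\mbox{in the layers},\qquad
[\![\ve]\!]\le0\quad\mbox{on the interfaces}.
\end{equation}

A perturbation consists of $h=\delta g$, the lapse perturbation $\varphi=\delta u$, a shift vector $\beta$, and the displacement $\xi$ of the fluid. It is adiabatic, which means
\begin{equation}\label{adiab}
\delta\ve=-\xi\cdot\nabla\ve-q\Theta,\qquad \delta p=-\xi\cdot\nabla p-b\Theta,\qquad \Theta:=\dv\xi+\tfrac12\tr h.
\end{equation}
Let $k$ be the second fundamental form of the time slices, and $v$ the fluid velocity seen by the normal observers. The linearized Einstein-Euler system is
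\begin{equation}\label{lin}
\begin{aligned}
\partial_th&=2Nk+\cL_\beta g,\qquad \partial_t\xi=Nv-\beta,\\
\partial_t(k-g\tr k)&=-\delta\cS,\\
q\,\partial_tv&=-N\big(\nabla\delta p+(\delta\ve+\delta p)\nabla u+q\nabla\varphi\big),\\
\delta R&=16\pi\,\delta\ve,\qquad \dv(k-g\tr k)=-8\pi qv.
\end{aligned}
\end{equation}
It is understood in the sense of distributions. On the interfaces $[\![\xi\cdot\nu]\!]=[\![b\Theta]\!]=0$, and $b\Theta=0$ on $\partial B$. The last line of \eqref{lin} contains the Hamiltonian and the momentum constraint.

In Section 2 we write the conserved energy of \eqref{lin} as the sum of a kinetic and a potential part. In Section 3 we prove that both are nonnegative on nonradial perturbations if \eqref{SC} holds. The main result is Theorem \ref{main}. If \eqref{SC} holds, there are no growing nonradial modes, and the energy controls every nonradial solution for all times. If \eqref{SC} fails, there are growing nonradial modes. For a barotropic star the first condition in \eqref{SC} is an equality. Hence all growing modes of such a star are radial, however large its central redshift may be. Our results concern the linearized system; decay and nonlinear stability are not addressed.

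The scheme of the proof is taken from the analysis of the Rayleigh-Taylor instability for the Verigin problem by Pr\"uss, Simonett and Wilke \cite{PSW18}. An eigenvalue identity shows that growth rates are real and ties them to the constrained second variation of the energy. The compression of the fluid is eliminated by completing a square. Growing modes are then counted by following a family of selfadjoint problems from small to large values of the spectral parameter.

The new ingredient is the treatment of the gravitational energy. In \eqref{squares} we write it as three nonnegative terms minus a single square. On solutions of the Hamiltonian constraint the potential energy does not depend on $\varphi$, and we use this freedom to make the negative square arbitrarily small. Several known tools enter here. Bounding the energy from below by a functional of the potential is familiar from Newtonian theory, see e.g.\ \cite{GuLi08}. The metric $N^2g$ is classical in the uniqueness theory of static stars \cite{BeSi92}, the quasi-spherical gauge is due to Bartnik \cite{Ba93}, and the transverse traceless decomposition to York \cite{Yo73}. Positivity of the kinetic energy and a variational principle for growth rates were obtained by Prabhu, Schiffrin and Wald \cite{PSW16}. We include proofs of these two facts in our function spaces.

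\subsection{Notations}
Unless indicated otherwise, derivatives, norms and integrals refer to $g$, and integrals extend over $\RR^3$. The space $\dot H^1$ is the completion of $C_c^\infty(\RR^3)$ in the norm $\|\nabla f\|_{L_2}$. Hardy's inequality $\||x|^{-1}f\|_{L_2}\le C\|\nabla f\|_{L_2}$ is used freely. For a symmetric form we write $\sK(X)=\sK(X|X)$. Forms are extended to complex arguments so as to be antilinear in the second one.

Every field is the orthogonal sum of its components of {\em degree} $\ell=0,1,2,\ldots$, that is, of its isotypic components under $SO(3)$. These include both parities and are indicated by a subscript $\ell$. A field is {\em nonradial} if its component of degree $0$ vanishes. All forms and operators below are invariant under rotations, so they do not couple different degrees.

\section{Energy and Equilibria}

\noindent
{\bf (a) Equilibria.}
The trace of $\cS=0$ gives $\Delta N=4\pi N(\ve+3p)$. Hence $\partial_\nu u>0$ for $x\ne0$, and $\partial_\nu u\asymp|x|$ near the origin. We may therefore write $p=P(u)$, and then $P'=-q$ and $\ve=-P-P'$. Set
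\begin{equation}\label{mu}
\sigma=-\frac{d\ve}{du},\qquad \mu=\sigma-\frac{q^2}{b},\qquad m=|\sigma|+\frac{q^2}{b}.
\end{equation}
We regard these as measures on $\overline B$. On an interface or a liquid surface, $\sigma$ has a surface part with density $-[\![\ve]\!]/\partial_\nu u$. Then $\nabla(Nq)=-N\sigma\nabla u$, and
$$\mbox{condition \eqref{SC} is equivalent to }\mu\ge0.$$
The measure $m$ is finite, its density is bounded near the origin, and $b\le Cq\le C'm$. By Rellich's theorem, compactness of the traces on spheres, and dominated convergence,
\begin{equation}\label{emb}
\mbox{the embedding }\dot H^1\hookrightarrow L_2(m)\mbox{ is compact.}
\end{equation}

Identities for the gravitational terms will be derived for smooth $\ve$ and smooth, compactly supported perturbations. After integration by parts they contain at most two derivatives of $\Omega$ and $N$, and $\sigma$ is integrated against continuous functions only. They therefore hold under (A1)--(A3) as well. To see this, mollify $\ve$ away from the origin and solve the radial equations \eqref{static} on a large ball with the same central data. Then $\Omega$ and $N$ converge in $W^2_r$ for all $r<\infty$, and $\sigma$ converges weakly as a measure.

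With the function $P$ fixed, consider compactly supported variations of
$$J(g,u)=-\int e^u\Big(\frac{R_g}{16\pi}+P(u)\Big)\,dV_g.$$
The first variation is $\frac1{16\pi}\int\langle\cS,h\rangle+\int N\varphi\,(\ve-R_g/16\pi)$, where $p=P(u)$ and $\ve=-P(u)-P'(u)$. So the equilibrium is a critical point, and the Hessian is the symmetric form
\begin{equation}\label{hess}
\sJ(h,\varphi|\tilde h,\tilde\varphi)=\frac1{16\pi}\int\big\langle\delta\cS|_{\delta p=-q\varphi},\tilde h\big\rangle
-\int N\tilde\varphi\Big(\sigma\varphi+\frac{\delta R}{16\pi}\Big).
\end{equation}
After one integration by parts it is of first order in each argument. Apart from $\sigma$, the coefficients of the lower order terms are $O((1+|x|)^{-2})$. Thus $\sJ$ is bounded on $\dot H^1\times\dot H^1$.

Now let $\gamma=N^2g$ and $W(u)=e^{-2u}P(u)$. The identity
$$R_\gamma\,dV_\gamma=(NR_g-4\Delta N+2N|\nabla u|^2)\,dV_g$$
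shows that, up to a divergence,
\begin{equation}\label{Jconf}
16\pi J=-\int\big(R_\gamma-2|du|^2_\gamma+16\pi W(u)\big)\,dV_\gamma.
\end{equation}
At the equilibrium we write $\gamma=ds^2+\vr(s)^2d\omega^2$, where $d\omega^2$ is the round metric on $S^2$. A prime denotes $\partial_s$, except on $P$ and $W$. With $H=2\vr'/\vr$, the Euler-Lagrange equations of \eqref{Jconf} are
\begin{equation}\label{radial}
\frac{\vr'^2-1}{\vr^2}=u'^2+8\pi W,\qquad \frac{\vr''}{\vr}=-u'^2+8\pi W,\qquad u''+Hu'=-4\pi W'.
\end{equation}
In particular $1\le\vr'\le C$, so that $\vr\asymp s\asymp|x|$, $H\asymp1/s$, and $0<u'\le C/s$. When we subtract the first equation from the second, the pressure drops out:
\begin{equation}\label{Hprime}
H'=-\frac2{\vr^2}-4u'^2.
\end{equation}

\bigskip\noindent
{\bf (b) The Energy.}
For $X=(h,\xi)$ and a function $\varphi$ we put
$$\chi=\xi\cdot\nabla u,\qquad\psi=\varphi+\chi.$$
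Let $\cX_0\supset\cX_1$ be the Hilbert spaces of all $X$ for which
\begin{align*}
\|X\|_0^2&=\int\frac1N\Big(\frac{|h|^2}{32\pi}+q|\xi|^2\Big),\\
\|X\|_1^2&=\|X\|_0^2+\int\big(|\nabla h|^2+b(\dv\xi)^2+m\chi^2\big)
\end{align*}
are finite, respectively. Here $\dv\xi$ is the distributional divergence in $B$. Thus $\xi\cdot\nu$ does not jump, and $\chi$ is defined on interfaces and on a liquid surface by the normal trace. The kinetic form on $\cX_0$ and the potential form on $\cX_1\times\dot H^1$ are
\begin{align}
\sK(X)&=\int\frac1N\Big(\frac{|h|^2-(\tr h)^2}{32\pi}+q|\xi|^2\Big),\nonumber\\
\sU(X,\varphi)&=\sJ(h,\varphi)+\int N\big(b\Theta^2-2q\Theta\psi+\sigma\psi^2\big)\label{U1}\\
&=\sJ(h,\varphi)+\int N\Big(b\Big(\Theta-\frac qb\psi\Big)^2+\mu\psi^2\Big).\label{U2}
\end{align}
Both are bounded. By \eqref{adiab} we have $q\psi-b\Theta=\delta p+q\varphi$ and $\sigma\psi-q\Theta=\delta\ve+\sigma\varphi$. So the fluid term in \eqref{U1} polarizes to
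$$\int N\big((\delta\ve+\sigma\varphi)\tilde\psi-(\delta p+q\varphi)\tilde\Theta\big).$$
We add \eqref{hess}, integrate by parts, and use $\nabla q=-(\sigma+q)\nabla u$. This gives
\begin{equation}\label{polar}
\begin{aligned}
\sU(X,\varphi|\tilde X,\tilde\varphi)&=\frac1{16\pi}\int\langle\delta\cS,\tilde h\rangle+\int N\tilde\varphi\Big(\delta\ve-\frac{\delta R}{16\pi}\Big)\\
&\quad+\int N\tilde\xi\cdot\big(\nabla\delta p+(\delta\ve+\delta p)\nabla u+q\nabla\varphi\big).
\end{aligned}
\end{equation}
On an interface or a liquid surface, the last integrand has the surface part $-N[\![b\Theta]\!]\,\tilde\xi\cdot\nu$. A gaseous surface produces no boundary term, since $d^{-1}(q\psi-b\Theta)\tilde\chi$ is integrable.

For a vector field $V$ let $DV=(\cL_Vg,-V)$. The first line of \eqref{lin} says that $Y:=\partial_tX-D\beta$ equals $(2Nk,Nv)$. By \eqref{polar}, the remaining equations and the boundary conditions have the weak form
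\begin{equation}\label{weak}
\sK(\partial_tY|\tilde X)+\sU(X,\varphi|\tilde X,\tilde\varphi)=0,\qquad \sK(Y|DV)=0,
\end{equation}
for all $\tilde X\in\cX_1$ and $\tilde\varphi,V\in\dot H^1$. The second equation is the momentum constraint. By a {\em solution} we mean a triple $X\in C^1(\RR;\cX_1)$, $\varphi,\beta\in C(\RR;\dot H^1)$ which satisfies \eqref{weak} with $Y\in C^1(\RR;\cX_0)$.

\bigskip\noindent
{\bf (c) Gauge and Constraint.}
The spacetime vector field $\tau\partial_t+V$ generates the gauge transformation
\begin{equation}\label{gauge}
(X,\varphi,\beta)\mapsto\big(X+DV,\ \varphi+V\cdot\nabla u+\partial_t\tau,\ \beta+\partial_tV-N^2\nabla\tau\big).
\end{equation}
The functional $J$ is invariant under diffeomorphisms, and the pair $(DV,V\cdot\nabla u)$ has $\Theta=\psi=0$. Hence, by density,
\begin{equation}\label{inv}
\sJ(\cL_Vg,V\cdot\nabla u\,|\,\cdot)=0,\qquad\sU(DV,V\cdot\nabla u\,|\,\cdot)=0
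\end{equation}
for all $V\in\dot H^1$ with $\nabla V\in H^1$.

The Hamiltonian constraint is the vanishing of $\sC(X|\tau):=\int N\tau(\delta\ve-\delta R/16\pi)$ for all $\tau$. This expression can be read off from either form:
\begin{equation}\label{C}
\sC(X|\tau)=\sU(X,\varphi|0,\tau)=-\sK\big(X|D(N^2\nabla\tau)\big).
\end{equation}
The first equality is contained in \eqref{polar}. For the second, let $V=N^2\nabla\tau$ and $w=N\tau$. Then $\cL_Vg=2(N\nabla^2w-w\nabla^2N)$, and $\nabla^2N-g\Delta N=N(\Ric_g-8\pi qg)$ by \eqref{static}. Therefore
$$\sK(X|DV)=\frac1{16\pi}\int\langle h,\nabla^2w-g\Delta w-w\Ric_g\rangle+\int Nq\big(\tfrac12\tau\tr h-\xi\cdot\nabla\tau\big).$$
The first integral is $\int w\,\delta R$. The second is $-\int w\,\delta\ve$, because $N\delta\ve=-\dv(Nq\xi)-\frac12Nq\tr h$. This proves \eqref{C}.

Let $\cT$ be the closure of $\{D(N^2\nabla\tau):\tau\in H^2\}$ in $\cX_0$. By \eqref{C}, the solutions of the Hamiltonian constraint form the closed subspace
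$$\cN=\{X\in\cX_0:\ \sK(X|T)=0\mbox{ for all }T\in\cT\}.$$
It contains $\cG:=D\dot H^1$, by \eqref{inv} and density.

Finally, for $X=(wg,0)$ we have $\delta R=-2\Delta w-16\pi\ve w$ and $\delta\ve=-\frac32qw$. Taking $w=Nf$ and using the equation for $\Delta N$, we find
\begin{equation}\label{conf}
\sC\big((Nfg,0)|\tau\big)=-\frac1{8\pi}\int N^2\nabla f\cdot\nabla\tau.
\end{equation}
We record the consequences which will be needed.

\begin{thm}\label{energy}
{\bf (a)} For $X\in\cN\cap\cX_1$, the number $\sU(X):=\sU(X,\varphi)$ does not depend on $\varphi\in\dot H^1$.\\[1mm]
{\bf (b)} Along a solution we have $X(t),Y(t)\in\cN$, and $\sE=\sK(Y)+\sU(X)$ is constant.\\[1mm]
{\bf (c)} Let $X\in\cX_1$ have compact support and degree $\ell\ge1$. Then there is $f\in H^1$ of degree $\ell$ such that $X+(Nfg,0)\in\cN$. It satisfies $\|\nabla f\|_{L_2}\le C\|\sC(X|\cdot)\|_{(\dot H^1)'}$, with $C$ independent of $\ell$.
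\end{thm}

\begin{proof}
Assertion (a) follows from \eqref{C}. The choice $\tilde X=0$ in \eqref{weak} gives $X\in\cN$, hence $Y\in\cN$. The choice $\tilde X=\partial_tX$, together with $\sK(\partial_tY|D\beta)=0$, gives $d\sE/dt=0$. In (c) we obtain $f\in\dot H^1$ from \eqref{conf} and the Lax-Milgram lemma. For large $|x|$ the radial coefficients of $f$ solve an ordinary differential equation with a regular singular point at infinity, whose solutions behave like $|x|^\ell$ and $|x|^{-\ell-1}$. Thus $f=O(|x|^{-2})$ and $f\in L_2$.
\end{proof}

\section{Positivity of the Energy}

\subsection{The Kinetic Energy}
We first fix the spatial gauge. In Euclidean norms, the tracefree part $(\cL_Vg_0)^{\rm tf}$ satisfies
$$\|(\cL_Vg_0)^{\rm tf}\|_{L_2}^2=2\|\nabla V\|_{L_2}^2+\tfrac23\|\dv V\|_{L_2}^2.$$
Hence, by orthogonal projection, each $h\in L_2$ determines a unique $V\in\dot H^1$ for which
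$$\big(\Omega^{-2}(h-\cL_Vg)\big)^{\rm tf}=(\Omega^{-2}h-\cL_Vg_0)^{\rm tf}$$
has zero Euclidean divergence. The map $\Omega^{-2}h\mapsto\nabla V$ is bounded in $L_2$. It commutes with translations, so it is bounded in $H^1$ too. Therefore
$$\Pi X:=X-DV$$
is a bounded projection in both $\cX_0$ and $\cX_1$. Its kernel in $\cX_0$ is $\cG$, and $D:\dot H^1\to\cG$ is an isomorphism. In particular, $\cT\subset\cG\subset\cN$, and every element of $\cT$ has the form $D(N^2\nabla\tau)$ with $\tau\in H^2_{loc}$.

Since $\cT\subset\cN$, we have $\sK(T)=0$ for each $T=(h,\xi)\in\cT$. This means
$$\|T\|_0^2=\frac1{32\pi}\int\frac{(\tr h)^2}{N}.$$
So the map $\cT\ni(h,\xi)\mapsto\tr h\in L_2$ is bounded from below. Its range contains that of $\tau\mapsto\dv(N^2\nabla\tau)$. The latter is dense, since this operator is selfadjoint on $H^2$ and injective. Hence the map is an isomorphism.

Consequently, for every $X\in\cN$ there is exactly one $X^\circ\in X+\cT$ whose metric component is tracefree. By the definition of $\cN$ we have $\sK(X)=\sK(X^\circ)=\|X^\circ\|_0^2$. As $\Pi X=\Pi X^\circ$, we arrive at the following statement.

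\begin{thm}\label{kinetic}
There is $c>0$ such that $\sK(X)=\|X^\circ\|_0^2\ge c\|\Pi X\|_0^2$ for all $X\in\cN$. For such $X$ we have $\sK(X)=0$ if and only if $X\in\cT$.
\end{thm}

\noindent
By \eqref{gauge}, replacing $Y$ by $Y^\circ$ amounts to passing to maximal slices, $\tr k=0$. On these slices $\sK(Y)=\int N(|k|^2/8\pi+q|v|^2)$.

\subsection{The Potential Energy}
We measure metric perturbations modulo gauge by the seminorm
$$[h]=\inf_{V\in C^1_c}\big\||x|^{-1}(h-\cL_Vg)\big\|_{L_2},$$
which is continuous on $\dot H^1$. Fix $\ell\ge1$ and put $\Lambda=\ell(\ell+1)$. Let $\gamma_S=\vr^2d\omega^2$ be the metric on the spheres $s={\rm const}$, with gradient $\nabla_S$ and divergence $\dv_S$. In Steps 1--3 the pair $(h,\varphi)$ is smooth, of degree $\ell$, and compactly supported in $\RR^3\setminus\{0\}$. It is not assumed to satisfy any constraint. Norms and integrals in these steps refer to $\gamma$.

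\medskip\noindent
{\bf Step 1.} We pass to the quasi-spherical gauge for $\gamma$. Every symmetric two-tensor on $S^2$ is the sum of a multiple of the metric and a Lie derivative of the metric. So $\eta:=\delta\gamma=N^2(h+2\varphi g)$ can be written as
$$\eta=2\alpha_0\,ds^2+2\,ds\,\gamma_S(z_0,\cdot)+\kappa\,\gamma_S+\cL^S_w\gamma_S.$$
Here $z_0$ and $w$ are vector fields on $S^2$ depending on $s$, and $\cL^S$ is the Lie derivative on $S^2$. For $\ell=1$ we take $w=0$. The decomposition is then unique for each $\ell\ge1$.

Let $a=\kappa/H$ and $V=a\partial_s+w$. Then
$$\cL_V\gamma=2a'\,ds^2+2\,ds\,\gamma_S(\nabla_Sa+w',\cdot)+aH\gamma_S+\cL^S_w\gamma_S.$$
By \eqref{inv}, the value of $\sJ$ is not changed if $(\eta,\varphi)$ is replaced by $(\eta-\cL_V\gamma,\phi)$, where
\begin{equation}\label{qs}
\begin{gathered}
\eta-\cL_V\gamma=2\alpha\,ds^2+2\,ds\,\gamma_S(z,\cdot),\\
\alpha=\alpha_0-a',\qquad z=z_0-w'-\nabla_Sa,\qquad\phi=\varphi-u'a.
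\end{gathered}
\end{equation}

\medskip\noindent
{\bf Step 2.} Since the equilibrium is a critical point, $\sJ$ may be computed along any curve with this tangent. We insert in \eqref{Jconf} the function $u+\phi$ and the metric
$$A^2ds^2+\gamma_S(d\omega+z\,ds,\,d\omega+z\,ds),\qquad A=1+\alpha.$$
Let $\Sigma$ be the tracefree part of $\frac12\cL^S_z\gamma_S$. The second fundamental form $II$ of the spheres has trace $(H-\dv_Sz)/A$ and tracefree part $-\Sigma/A$. Up to a divergence, the scalar curvature equals $2/\vr^2+(\tr II)^2-|II|^2$. Hence $16\pi J$ is the integral of
\begin{align*}
&\frac1A\Big(|\Sigma|^2-\tfrac12(H-\dv_Sz)^2+2(u'+\phi'-z\cdot\nabla_S\phi)^2\Big)\\
&\qquad+A\Big(2|\nabla_S\phi|^2-\frac2{\vr^2}-16\pi W(u+\phi)\Big)
\end{align*}
with respect to $\vr^2ds\,d\omega$. The terms of second order in $(\alpha,z,\phi)$ give $8\pi\sJ$. The second order part of $(y_0+y_1)^2/(1+\alpha)$ in $(y_1,\alpha)$ is $(y_1-y_0\alpha)^2$. We integrate $z\cdot\nabla_S\phi$ by parts, express $W'$ by \eqref{radial}, and obtain
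\begin{equation}\label{second}
\begin{aligned}
8\pi\sJ=\int\Big(&|\Sigma|^2-\tfrac12(\dv_Sz+H\alpha)^2+4u'\phi\,(\dv_Sz+H\alpha)\\
&+2(\phi'-u'\alpha)^2+4u''\alpha\phi+2|\nabla_S\phi|^2-8\pi W''\phi^2\Big).
\end{aligned}
\end{equation}

\medskip\noindent
{\bf Step 3.} Put $\phi=u'\zeta$. Differentiating the last equation in \eqref{radial} gives
$$\vr^{-2}(\vr^2u'')'=-(4\pi W''+H')u'.$$
We multiply by $u'\zeta^2$ and integrate. The result is
$$\int\big(\phi'^2-4\pi W''\phi^2\big)=\int\big(u'^2\zeta'^2+H'\phi^2\big).$$
Moreover, $u'\phi'-u''\phi=u'^2\zeta'$. So the second line of \eqref{second} contributes
$$\int\Big(2u'^2(\zeta'-\alpha)^2+2\Big(\frac\Lambda{\vr^2}+H'\Big)\phi^2\Big).$$
Now insert \eqref{Hprime}. The term $-8u'^2\phi^2$ which appears is exactly the one that completes the square in the first line of \eqref{second}. With
$$F(h,\varphi):=\dv_Sz+H\alpha-4u'\phi$$
we have proved
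\begin{equation}\label{squares}
8\pi\sJ(h,\varphi)=\int\Big(|\Sigma|^2+2u'^2(\zeta'-\alpha)^2+\frac{2(\Lambda-2)}{\vr^2}\phi^2-\tfrac12F^2\Big).
\end{equation}

For a vector field of degree $\ell$ on the spheres,
$$\int|\Sigma|^2=\frac{\Lambda-2}2\int\frac{|z|^2}{\vr^2},\qquad\int(\dv_Sz)^2\le\Lambda\int\frac{|z|^2}{\vr^2}.$$
If $\ell\ge2$, the nonnegative terms in \eqref{squares} therefore control $z/\vr$, $\dv_Sz$ and $\phi/\vr$ in $L_2$, uniformly in $\ell$. Together with $F$ they control $H\alpha$. By \eqref{qs}, $|h-\cL_Vg|\le C(|\alpha|+|z|+|\phi|)$. Hence
\begin{equation}\label{lower}
\sJ(h,\varphi)\ge c_\ell[h]^2-C\|F(h,\varphi)\|_{L_2}^2,
\end{equation}
where $c_1=0$, and $c_\ell=c>0$ is independent of $\ell\ge2$.

\medskip\noindent
{\bf Step 4.} We express $F$ in the original gauge. From \eqref{qs}, \eqref{Hprime} and $Ha'=\kappa'-H'a$ we get
\begin{equation}\label{F}
F(h,\varphi)=\dv_S(z_0-w')+H\alpha_0-\kappa'+\frac{\Lambda-2}{H\vr^2}\,\kappa-4u'\varphi.
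\end{equation}
In $L_2$ of each sphere this is bounded by $C_\ell(|\nabla\eta|+|\eta|/s+|\varphi|/s)$. So $F$ extends to a bounded operator from the pairs of degree $\ell$ in $\dot H^1\times\dot H^1$ to $L_2$. The pairs used so far are dense in that space, and thus \eqref{lower} holds on all of it.

For $h=0$ we have $\eta=2\varphi\gamma$, that is, $\alpha_0=\varphi$, $\kappa=2\varphi$ and $z_0=w=0$. Therefore
$$F(0,\varphi)=-2\varphi'+a_\ell\,\varphi,\qquad a_\ell=H+\frac{2(\Lambda-2)}{H\vr^2}-4u',$$
and $a_\ell=\Lambda/s+O(s)$ as $s\to0$. Suppose that a function $y\in L_2$ of degree $\ell$ is orthogonal in $L_2(dV_\gamma)$ to the range of $F(0,\cdot)$. Then $2(\vr^2y)'+a_\ell\vr^2y=0$. A nonzero solution of this equation behaves like $s^{-2-\Lambda/2}$ at the origin and is not square integrable. So $y=0$, and the range of $F(0,\cdot)$ is dense among the $L_2$-functions of degree $\ell$.

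\medskip\noindent
{\bf Step 5.} Assume $\mu\ge0$, and let $X\in\cN\cap\cX_1$ have degree $\ell$. By Theorem \ref{energy}(a), \eqref{U2} and \eqref{lower},
$$\sU(X)=\sU(X,\varphi)\ge\sJ(h,\varphi)\ge c_\ell[h]^2-C\|F(h,0)+F(0,\varphi)\|_{L_2}^2$$
for {\em every} $\varphi\in\dot H^1$ of degree $\ell$. By Step 4, the last term can be made arbitrarily small. Summation over $\ell$ yields the relativistic Antonov-Lebovitz inequality.

\begin{thm}\label{potential}
Suppose that \eqref{SC} holds. Then there is $c>0$ such that
$$\sU(X)\ge c\sum_{\ell\ge2}[h_\ell]^2\ge0$$
for every nonradial $X=(h,\xi)\in\cN\cap\cX_1$.
\end{thm}

\section{Stability of Spherical Equilibria}

A {\em mode} is a complex solution $e^{\lambda t}(X,\varphi,\beta)$ with $\lambda\neq0$. With $Y=\lambda X-D\beta$ it satisfies
\begin{equation}\label{mode}
\lambda\sK(Y|\tilde X)+\sU(X,\varphi|\tilde X,\tilde\varphi)=0,\qquad\sK(Y|DV)=0
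\end{equation}
for all test fields. We call it {\em growing} if ${\rm Re}\,\lambda>0$ and it is not a gauge transform \eqref{gauge} of zero. The outgoing modes of the classical theory \cite{ThCa67} with ${\rm Re}\,\lambda>0$ decay exponentially in space and fall under this definition. We are now able to state the main theorem.

\begin{thm}\label{main}
Let an equilibrium satisfy {\bf (A1)}--{\bf (A3)}.\\[1mm]
{\bf (a)} The rate $\lambda$ of every growing mode is real.\\[1mm]
{\bf (b)} If \eqref{SC} holds, there is no nonradial growing mode. Every nonradial solution satisfies, for all $t\in\RR$,
\begin{equation}\label{bound}
\|Y^\circ(t)\|_0^2+c\sum_{\ell\ge2}[h_\ell(t)]^2\le\sE,\qquad\|\Pi X(t)\|_0\le\|\Pi X(0)\|_0+C|t|\,\sE^{1/2}.
\end{equation}
If the star is also radially stable, i.e.\ $\sU\ge0$ on the elements of degree $0$ in $\cN\cap\cX_1$, then there is no growing mode at all, and \eqref{bound} holds for every solution.\\[1mm]
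{\bf (c)} For each $\ell\ge1$, the number of linearly independent growing modes of degree $\ell$, counted modulo gauge, equals the Morse index of $\sU$ on the elements of degree $\ell$ in $\cN\cap\cX_1$. Each rate has finite multiplicity. The rates are bounded and can accumulate only at $0$.\\[1mm]
{\bf (d)} If the first condition in \eqref{SC} fails somewhere, there are infinitely many growing modes of each degree $\ell\ge1$. If $[\![\ve]\!]>0$ on some interface, there is a growing mode of each sufficiently large degree.\\[1mm]
In particular, nonradial growing modes exist if and only if \eqref{SC} is violated.
\end{thm}

\noindent
The linear growth in \eqref{bound} cannot be avoided, since a slow stationary rotation displaces the fluid at a constant rate. The proof occupies the next two subsections.

\subsection{The Eigenvalue Problem}
We first check that a mode with $\Pi X=0$ is pure gauge. In this case $X=DV$ with $\nabla V\in H^1$, and $Y=D(\lambda V-\beta)\in\cG$. The second equation in \eqref{mode} gives $\sK(Y)=0$. By Theorem \ref{kinetic}, $Y\in\cT$, that is, $\beta=\lambda V-N^2\nabla\tau$. By \eqref{inv} and \eqref{C}, the first equation reduces to
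$$\sC(\tilde X|f)=0,\qquad f:=\varphi-V\cdot\nabla u-\lambda\tau,$$
for all compactly supported $\tilde X$. According to \eqref{C}, this says that $N^2\nabla f$ is a Killing field of $g$ which vanishes in $B$. Hence $f$ is constant and can be absorbed in $\tau$, which proves the claim.

Conversely, suppose that a mode is generated by $e^{\lambda t}(\tau\partial_t+V)$, with no decay imposed on $\tau$ or $V$. Subtracting an element of $\cG$, we may assume $X=\Pi X$. Then $(\cL_Vg_0)^{\rm tf}\in L_2$ is divergence free, hence biharmonic, hence zero. So $V$ is a conformal Killing field of $g_0$. Since $\cL_Vg\in L_2$, it is a Euclidean Killing field. By \eqref{gauge},
$$\lambda^2V=\lambda\beta+N^2\nabla(\varphi-V\cdot\nabla u)\in L_6+L_2,$$
so $V=0$. Thus a mode is pure gauge if and only if $\Pi X=0$.

Now consider a growing mode, and note that $X,Y\in\cN$. We take $(\tilde X,\tilde\varphi)=(X,\varphi)$ in \eqref{mode}. As $\sK(Y)=\bar\lambda\,\sK(Y|X)$, we obtain the eigenvalue identity
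\begin{equation}\label{identity}
\lambda\,\sK(Y)+\bar\lambda\,\sU(X)=0.
\end{equation}
Here $\sK(Y)\ge c|\lambda|^2\|\Pi X\|_0^2>0$ by Theorem \ref{kinetic}. Hence $\lambda^2$ is real, so that $\lambda>0$ and $\sU(X)<0$. This proves (a). In view of Theorem \ref{potential}, it also proves the statements on modes in (b).

The first inequality in \eqref{bound} follows from Theorems \ref{energy}(b), \ref{kinetic} and \ref{potential}. The second follows from the first, since $\partial_t\Pi X=\Pi Y^\circ$. This completes the proof of (b).

\subsection{Positive Eigenvalues}
Fix $\ell\ge1$, and let
$$Z_\ell=\{X\in\cN\cap\cX_1:\ X\mbox{ has degree }\ell,\ \Pi X=X\},$$
with the norm of $\cX_1$. By \eqref{inv} and \eqref{C}, we have $\sU(X)=\sU(\Pi X)$ on $\cN\cap\cX_1$. So the Morse index in Theorem \ref{main}(c) is that of $\sU$ on $Z_\ell$.

\medskip\noindent
{\bf (a)} {\em Reduction to a selfadjoint family}\\
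For $X\in\cN$, let $QX$ be the element of least norm $\|\cdot\|_0$ among those elements of $X+\cG$ whose metric component is tracefree. The map $Q$ is linear and bounded. With respect to $\sK$, the element $QX$ is orthogonal to the tracefree elements of $\cG$ and to $\cT$, hence to all of $\cG$. We set
$$\sM(X|\tilde X)=\sK(QX|Q\tilde X)=\sK(QX|\tilde X),\qquad\sB_\lambda=\lambda^2\sM+\sU.$$
Since $\Pi QX=\Pi X$, we have $\sM(X)\asymp\|X\|_0^2$ on $Z_\ell$. We claim that for $\lambda>0$ the modes of degree $\ell$, modulo gauge, correspond one-to-one to the kernel of $\sB_\lambda$ on $Z_\ell$.

If $(X,\varphi,\beta)$ is such a mode and $\tilde X\in Z_\ell$, then $\sK(Y|\tilde X)=\sK(Y|Q\tilde X)=\lambda\sM(\Pi X|\tilde X)$. So $\Pi X$ lies in the kernel.

Conversely, let $X$ lie in the kernel. Define $\beta\in\dot H^1$ by $Y:=\lambda QX=\lambda X-D\beta$. Then the second equation in \eqref{mode} holds. For $\varphi\in\dot H^1$ of degree $\ell$, consider the functional
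$$\Phi(\tilde X)=\lambda\sK(Y|\tilde X)+\sU(X,\varphi|\tilde X,0)$$
on the elements of degree $\ell$ in $\cX_1$. Whatever $\varphi$ is, $\Phi$ vanishes on $Z_\ell$ and on $\cG\cap\cX_1$, hence on $\cN\cap\cX_1$. The first term vanishes for $\tilde X=(Nfg,0)$, because $Y$ is tracefree. The second term is bounded for $f\in\dot H^1$. By \eqref{C}, \eqref{conf} and the Lax-Milgram lemma, we can choose $\varphi$ such that $\Phi(Nfg,0)=0$ for all $f$. Theorem \ref{energy}(c) then shows that $\Phi$ vanishes on compactly supported fields, and therefore everywhere. Since $X\in\cN$, the test function $\tilde\varphi$ does not contribute to \eqref{mode}. So $(X,\varphi,\beta)$ is a mode.

\medskip\noindent
{\bf (b)} {\em Compactness}\\
We show that, for every $\lambda>0$, the form $\sB_\lambda$ on $Z_\ell$ is the sum of a coercive and a compact form. A bounded symmetric form is compact if it tends to zero along weakly null sequences. In this step constants may depend on $\ell$.

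We evaluate $\sU(X)$ with $\varphi=-\frac16\tr h$. Then $\eta=N^2(h+2\varphi g)$ is tracefree, and $\Pi X=X$ implies $|\dv_\gamma\eta|\le C(1+|x|)^{-2}|\eta|$. The second variation of \eqref{Jconf} becomes
$$16\pi\sJ(h,\varphi)=\int\big(\tfrac12|\nabla\eta|_\gamma^2+4|d\varphi|_\gamma^2\big)\,dV_\gamma+\ldots$$
Each omitted term contains an undifferentiated factor $\eta$ or $\varphi$, with a coefficient which is $O((1+|x|)^{-2})$ or a bounded multiple of $\sigma$. These terms are compact on $H^1$.

Next let $\xi_\nu=\xi\cdot\nu$. As the degree is fixed, in $L_2$ of each sphere we have
\begin{equation}\label{xi}
|\partial_\nu\xi_\nu-\dv\xi|\le C|\xi|/|x|,\qquad|\nabla\chi|\le C(|\dv\xi|+|\xi|).
\end{equation}
The second estimate uses $\partial_\nu u\le C|x|$. We combine it with the trace theorem and, at a gaseous surface, with the Hardy inequality
$$\int_0^1t^{n-1}y^2\,dt\le C\int_0^1t^{n+1}(\dot y^2+y^2)\,dt.$$
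This gives
$$\int m\chi^2\le C\int\big(b(\dv\xi)^2+q|\xi|^2\big).$$
It therefore suffices to prove that the fluid term in \eqref{U1} differs from $\int Nb(\dv\xi)^2$ by a compact form. All terms which contain $\tr h$ or $\varphi$ are compact by \eqref{emb}. There remains
\begin{equation}\label{rest}
\int N\big(\sigma\chi^2-2q\chi\dv\xi\big).
\end{equation}

By \eqref{xi}, $X\mapsto\chi$ is bounded into $H^1$ on every smaller ball, and on $B$ itself if the surface is liquid. The corresponding part of \eqref{rest} is compact. At a gaseous surface $q=o(m)$, so $X\mapsto\chi$ is compact into $L_2(q)$. Let $\theta$ be a radial cut-off function which is supported near $\partial B$ and equals $1$ there. Using $\nabla(Nq)=-N\sigma\nabla u$ we get
$$\int N\theta\sigma\chi^2=\int Nq\,\dv\big(\theta\,\partial_\nu u\,\xi_\nu^2\,\nu\big)=2\int N\theta q\chi\,\partial_\nu\xi_\nu+O\big(\|\chi\|_{L_2(q)}^2\big).$$
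No boundary term occurs, since $d^{n-1}\chi^2$ is integrable. By \eqref{xi}, the part of \eqref{rest} with weight $\theta$ is thus $O(\|\chi\|_{L_2(q)}\|\xi\|_{L_2(q)})$. Hence it is compact as well.

\medskip\noindent
{\bf (c)} {\em Small $\lambda$}\\
As $\lambda\to0+$, the Morse index of $\sB_\lambda$ increases to that of $\sU$. We construct negative directions of $\sU$ when \eqref{SC} fails.

Let $\chi$ be smooth, of degree $\ell$, and compactly supported in $B\setminus\{0\}$. Put $\xi_\nu=\chi/\partial_\nu u$. Since $\ell\ge1$, the tangential part of $\xi$ can be chosen on each sphere, as a gradient, so that $\dv\xi=q\chi/b$. By \eqref{U2} and \eqref{adiab},
$$\sU\big((0,\xi),0\big)=\int N\mu\chi^2,\qquad\sC\big((0,\xi)|\tau\big)=\int N\mu\chi\tau.$$
Theorem \ref{energy}(c) provides $f$ with $X=(Nfg,\xi)\in Z_\ell$. The form $\sU$ depends on $\xi$ only through $\chi$ and $\dv\xi$, and therefore
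\begin{equation}\label{test}
\Big|\sU(X)-\int N\mu\chi^2\Big|\le C\|\nabla f\|_{L_2}\|\chi\|_{L_2(m)},
\end{equation}
with $C$ independent of $\ell$. By \eqref{emb} and duality, $\chi\mapsto f$ is the restriction of a compact operator from $L_2(m)$ to $\dot H^1$ which does not depend on $\ell$.

If the first condition in \eqref{SC} fails, then $N\mu\le-cm$ on some shell. Choose a sequence $\chi_j$ of degree $\ell$ which is supported in this shell and orthonormal in $L_2(m)$. By compactness and \eqref{test}, $\sU$ is negative definite on the span of the corresponding $X_j$, $j\ge j_0$, once $j_0$ is large. So the Morse index is infinite.

If $[\![\ve]\!]>0$ on an interface, choose a radial cut-off function $\theta$, concentrated near it, with $\int N\mu\theta^2<0$. Let $\chi$ be the product of $\theta$ and a normalized spherical harmonic of degree $\ell$. Then $\int N\mu\chi^2$ is negative and independent of $\ell$, while $\chi$ tends to $0$ weakly in $L_2(m)$ as $\ell\to\infty$. By \eqref{test}, $\sU(X)<0$ for all large $\ell$.

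\medskip\noindent
{\bf (d)} {\em Large $\lambda$}\\
The form $\sB_\lambda$ is coercive on $Z_\ell$ for large $\lambda$. Otherwise there are $\lambda_j\to\infty$ and $X_j\in Z_\ell$ with $\|X_j\|_1=1$ and $\sB_{\lambda_j}(X_j)\le1/j$. Then $\sM(X_j)\to0$, so $X_j\to0$ in $\cX_0$ and weakly in $\cX_1$. By step (b), $\liminf\sB_1(X_j)>0$. This contradicts $\sB_1\le\sB_{\lambda_j}$.

Let $e_1(\lambda)\le e_2(\lambda)\le\ldots$ be the min-max values of $\sB_\lambda$ relative to $\|\cdot\|_1^2$. They are continuous and nondecreasing in $\lambda$, and positive for large $\lambda$. By step (b), those which are nonpositive at some $\lambda>0$ are eigenvalues, and there are only finitely many of them.

If $\sU$ is negative definite on a subspace of dimension $j$, then $e_j(\lambda)<0$ for small $\lambda$. Each of $e_1,\ldots,e_j$ must then vanish at some $\lambda>0$. So the kernels of the forms $\sB_\lambda$, $\lambda>0$, have total dimension at least $j$. On the other hand, kernels belonging to different values of $\lambda$ are orthogonal with respect to $\sM$. Hence, for $\lambda_0\ge0$, the form $\sB_{\lambda_0}$ is negative definite on the sum of the kernels with $\lambda>\lambda_0$. For $\lambda_0=0$ this shows that the total dimension equals the Morse index of $\sU$. For $\lambda_0>0$ it shows that only finitely many modes have a rate above $\lambda_0$.

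Together with step (a), this proves assertion (c) of Theorem \ref{main}. Assertion (d) now follows from step (c). \qed

\end{document}
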